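\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem*{example}{Example}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\M}{M}
\DeclareMathOperator{\B}{B}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\diag}{diag}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}

\begin{document}
\baselineskip=14pt
\title[Engel conditions and the Lazard correspondence]{Engel conditions, the Lazard correspondence, and the exponent of the Schur multiplier}
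\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a finite $p$-group and $\nu(G)$ the largest nilpotency class of an abelian-by-cyclic section of $G$. We prove that the Lazard correspondence holds whenever
\[
p>8\,\nu(G),
\]
with no restriction on the class of $G$. In particular, it holds for all finite $n$-Engel $p$-groups with $p>8n$. The main step is the construction of the Baker--Campbell--Hausdorff group law on nilpotent $m$-Engel Lie algebras over $\ZZ_{(p)}$ for $p>2m$. Both bounds are optimal up to a constant factor. As a consequence, these groups satisfy Kirillov's character formula and Schur's exponent conjecture.
\end{abstract}
\maketitle

\section{Introduction}

\noindent Let $p$ be a prime and let $L$ be a \emph{$p$-Lie ring}, that is, a finite nilpotent Lie ring of $p$-power order. If the class of $L$ is less than $p$, then the Baker--Campbell--Hausdorff formula makes sense in $L$ and turns it into a group. Lazard \cite{La54} proved that every finite $p$-group of class less than $p$ comes from a unique Lie ring in this way. This explains much of the good behaviour of such groups. For example, their characters are given by coadjoint orbits (\cite{Kaz,BS}), and in class at most $p-2$ their Schur multipliers are those of the Lie rings (\cite{EHZ}).

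For general $p$-groups this behaviour is lost. Garc\'ia-Rodr\'iguez, Jaikin-Zapirain and Jezernik \cite{GJJ} showed that, in every characteristic, coadjoint orbits give the wrong character degrees for some algebra groups. This disproved the fake degree conjecture. They also drew attention to the exponent of the Schur multiplier $\M(G)$, for which the general bound in terms of $\exp G$ (\cite{Mor07}) rests on the Restricted Burnside Problem. The divisibility $\exp\M(G)\mid\exp G$, known as Schur's exponent conjecture, fails even in odd order (\cite{VL}). One would like to know what causes these failures.

\begin{question}\label{q}
Is a large nilpotency class in itself an obstruction to the Lazard correspondence?
\end{question}

We show that it is not, and that it is enough to control how single elements act on abelian sections. Suppose that $U/W$ is an abelian section of a finite $p$-group $G$ and that $y\in G$ normalizes $U$ and $W$. Then $y-1$ is a nilpotent endomorphism of $U/W$. Let $\nu(G)$ be the least $n\geq1$ such that $(y-1)^n=0$ in all these situations. For $G\neq1$ this is the largest class of an abelian-by-cyclic section of $G$. If $G$ is $n$-Engel, then $\nu(G)\le n$. For a $p$-Lie ring $L$ we define $\nu(L)$ in the same way, with subrings in place of subgroups and $\ad y$ in place of $y-1$. A Lie ring is \emph{$m$-Engel} if $(\ad y)^m=0$ for all its elements $y$. Our main result is the following.

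\begin{theorem}\label{t:main}
Let $p>8n$. Every $p$-Lie ring $L$ with $\nu(L)\le n$ is $(4n-1)$-Engel, and the Baker--Campbell--Hausdorff law of Theorem \ref{t:bch} makes it a group $\Gamma(L)$. The functor $\Gamma$ is an equivalence of categories
\[
\{\text{$p$-Lie rings with $\nu\le n$}\}\longrightarrow\{\text{finite $p$-groups with $\nu\le n$}\}.
\]
The subgroups of $\Gamma(L)$ are the subrings of $L$, and its normal subgroups are the ideals.
\end{theorem}

The condition on $p$ cannot be weakened to $p\geq n$. Indeed, all the groups in the theorem are regular, while $C_p\wr C_p$ is irregular and has $\nu=p$.

Lazard's theorem only requires the three-generator subgroups to have class less than $p$. So it was known to apply to finite $n$-Engel $p$-groups once $p$ exceeds the bound for that class given by the work of Kostrikin and Zelmanov; see \cite{dE} for a recent use of this. However, the class of Engel Lie algebras grows at least exponentially with the Engel length (\cite{AR}), whereas our condition is linear. A partial extension of the correspondence in another direction, to products of normal subgroups of class less than $p$, is due to Glauberman \cite{Gl}.

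The first difficulty is to define the group law, since the usual series has arbitrarily high powers of $p$ in its denominators. For $p>2m$ and $x$ in an $m$-Engel Lie algebra over $\ZZ_{(p)}$, put $e^x=\sum_{i<m}(\ad x)^i/i!$.

\begin{theorem}\label{t:bch}
Let $p>2m$. There is a unique series
\[
x*y=x+y+\sum_{k\geq2}H_k(x,y),
\]
with $H_k$ homogeneous of degree $k$ in the free $m$-Engel Lie algebra over $\ZZ_{(p)}$, such that the identities
\begin{equation}\label{e:axioms}
(x*y)*z=x*(y*z),\qquad x*y=(e^xy)*x
\end{equation}
hold in every nilpotent $m$-Engel Lie algebra $L$ over $\ZZ_{(p)}$. It makes $L$ a group $\Gamma(L)$ in which $x^k=kx$. Over $\QQ$ it agrees with the Baker--Campbell--Hausdorff series.
\end{theorem}

No such series exists for $m=p$, because the Lie algebra associated with a group of exponent $p$ is $(p-1)$-Engel.

Our first application concerns the orbit method. The fake degree conjecture for a nilpotent algebra $J$ says that the character degrees of $1+J$, with multiplicities, are the square roots of the sizes of the orbits of $1+J$ on $J^*$. It holds when $J^p=0$ (\cite{Sa}). In the second statement below, $J^p$ need not vanish.

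\begin{corollary}\label{c:orbit}
\leavevmode
\begin{enumerate}
\item Let $G=\Gamma(L)$, where $L$ is an $m$-Engel $p$-Lie ring and $p>2m$. (This includes every finite $p$-group with $p>8\nu(G)$.) The irreducible characters of $G$ are the functions
\[
|\Omega|^{-1/2}\sum_{\mu\in\Omega}\mu,
\]
one for each orbit $\Omega$ of $G$ on $\Hom(L,\mathbb C^*)$.
\item Let $J$ be a finite dimensional nilpotent associative algebra over a finite field of characteristic $p$. If $x^n=0$ for all $x\in J$ and $p>4n-2$, then the fake degree conjecture holds for $J$.
\end{enumerate}
\end{corollary}

Our second application concerns the Schur multiplier and its quotient $\B_0(G)$, the Bogomolov multiplier (\cite{Mor12}). Schur's conjecture is known for powerful groups (\cite{LM}), for $3$-Engel groups (\cite{Mor08}), and for odd $p$ in class at most $2p-2$ (\cite{XZ}). The Bogomolov multipliers of a group and its Lie ring were compared in the classical range in \cite{APN}. Let $\nu_0(G)\le\nu(G)$ be defined like $\nu(G)$, but using only elementary abelian sections.

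\begin{theorem}\label{t:schur}
Let $G$ be a finite $p$-group.
\begin{enumerate}
\item Suppose that $G=\Gamma(L)$, where $L$ is $m$-Engel and $p>2m+2$. (This holds whenever $p>8\nu(G)$.) Then
\[
\M(G)\cong\M(L),\qquad\B_0(G)\cong\B_0(L),\qquad\exp\M(G)\mid\exp G.
\]
\item If $p>8\nu_0(G)+16$, then $G$ is regular and $\exp\M(G)\mid\exp G$.
\end{enumerate}
\end{theorem}

Thus every irregular $p$-group, and every $p$-group violating Schur's conjecture, has an element that acts on an elementary abelian section with a Jordan block of size at least $p/8-2$. The proofs do not use the solution of the Restricted Burnside Problem. We do not obtain a new bound on $\exp\M(G)$ for arbitrary $G$: a group of exponent $p$ can have $\nu=p-1$, which is outside our range.

We build the group law one degree at a time, following Lazard's method in \cite{La55}. The use of binomial coefficients to remove obstructions goes back to that work and to Dold and Puppe \cite{DP}. The new points are these. Conjugation makes the obstruction a braided cocycle, so it can survive only in degrees that are powers of $p$. In those degrees it is detected by monomials in which one variable dominates, and the Engel identity kills such monomials.

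\section{Proofs of the results}

\subsection{Proof of Theorem \ref{t:bch}}
Put $R=\ZZ_{(p)}$ and assume that $p>2m$. Since $m!$ is invertible in $R$, the $m$-Engel identity is equivalent to its full linearization. Hence it is preserved by extension of scalars, and the free $m$-Engel algebras are graded by the degree in each generator. Since $2m-2<p$, each $e^x$ is an automorphism and $e^{sx}e^{tx}=e^{(s+t)x}$. Throughout this subsection $s$ and $t$ are commuting indeterminates.

\begin{lemma}\label{l:weight}
Consider a Lie monomial in which $x$ occurs $a$ times and the other variables occur $b\geq1$ times in total. If $a>(m-1)b$, then it vanishes in every $m$-Engel Lie algebra.
\end{lemma}

\begin{proof}
As $\ad x$ is a derivation, the monomial is a linear combination of Lie products of $b$ factors $(\ad x)^iy$, where $y$ is one of the other variables and the exponents $i$ add up to $a$. One of these exponents is at least $m$.
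\end{proof}

In the next lemma a \emph{polynomial} is an element of a free algebra in a variety of Lie or associative $R$-algebras defined by multilinear identities. It may involve further variables as parameters, and its degree refers to the displayed variables only. We call a homogeneous polynomial $f(x,y)$ a \emph{cocycle} if $f(x,0)=f(0,y)=0$ and
\[
f(x,y)+f(x+y,z)=f(y,z)+f(x,y+z).
\]
We count $1$ as a power of $p$. If $d\geq1$ is not a power of $p$, then some $\binom di$ with $0<i<d$ is a unit of $R$.

\begin{lemma}\label{l:cocycle}
Let $d\geq1$.
\begin{enumerate}
\item If $g(x)\neq0$ is additive and homogeneous of degree $d$, then $d$ is a power of $p$.
\item Let $f$ be a cocycle of degree $d$, where $d$ is neither a power of $p$ nor a sum of two powers of $p$. Then $f(x,y)=g(x+y)-g(x)-g(y)$, where $g(x)$ is a multiple of a coefficient of $f(sx,tx)$.
\item Let $f\neq0$ be a symmetric cocycle of degree $d$ with $f(sx,tx)=0$. Then $f$ has a non-zero component of bidegree $(a,b)$ with $b\geq1$ and $a\geq(p-1)b$.
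\end{enumerate}
\end{lemma}

\begin{proof}
The first statement follows from $((s+t)^d-s^d-t^d)g=0$.

A cocycle defines a central extension of the free module on the variables. If $f$ is symmetric, this extension is abelian, and so
\begin{multline*}
f(x_1+x_2,y_1+y_2)+f(x_1,x_2)+f(y_1,y_2)\\
=f(x_1+y_1,x_2+y_2)+f(x_1,y_1)+f(x_2,y_2).
\end{multline*}
Put $x_1=sx$, $x_2=tx$, $y_1=sy$, $y_2=ty$ and $g_{s,t}(x)=f(sx,tx)$. We get
\begin{equation}\label{e:sym}
\bigl((s+t)^d-s^d-t^d\bigr)f(x,y)=g_{s,t}(x+y)-g_{s,t}(x)-g_{s,t}(y).
\end{equation}

For any cocycle, $f(x,y)-f(y,x)$ is the commutator map of the extension. So it is additive in each variable, and so are its bihomogeneous components. Under the hypothesis of (2) they vanish by (1). Thus $f$ is symmetric, and (2) follows from \eqref{e:sym}.

In (3), equation \eqref{e:sym} shows that $d$ is a power of $p$. Let $f_a$ be the non-zero component of $f$ with the largest degree $a$ in $x$, and put $b=d-a$. Then $a,b\geq1$. The terms of degree $a$ in $x$ in the cocycle identity give
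\[
f_a(x,y)+f_a(x,z)=f_a(x,y+z).
\]
By (1), $b$ is a power of $p$. Hence $b\le d/p$ and $a\geq(p-1)b$.
\end{proof}

We return to the free $m$-Engel Lie algebra. For a polynomial $g(x,y)$ put
\[
\delta g(x,y,z)=g(x,y)+g(x+y,z)-g(y,z)-g(x,y+z).
\]

\begin{lemma}\label{l:obstruction}
Let $\omega(x,y,z)$ and $c(x,y)$ be homogeneous of degree $k\geq2$ in the free $m$-Engel Lie algebra. Suppose that they vanish when one argument is $0$ and that
\begin{align}
\omega(x,y,z)+\omega(x,y+z,w)+\omega(y,z,w)&=\omega(x+y,z,w)+\omega(x,y,z+w),\label{e:pent}\\
\omega(x,y,z)+c(x,y+z)+\omega(y,z,x)&=c(x,y)+\omega(y,x,z)+c(x,z),\label{e:hex1}\\
-\omega(x,y,z)+c(x+y,z)-\omega(z,x,y)&=c(y,z)-\omega(x,z,y)+c(x,z).\label{e:hex2}
\end{align}
Then $\omega=\delta g$ for some homogeneous $g(x,y)$ of degree $k$.
\end{lemma}

\begin{proof}
Suppose first that $k$ is not a power of $p$. Equations \eqref{e:pent}--\eqref{e:hex2} are the pentagon and hexagon axioms of a braided monoidal category with associator $\omega$ and braiding $c$. Its objects are the integral linear combinations of the variables, and the automorphism group of each object is the additive group of the free algebra (\cite[\S3]{JS}). By the coherence theorem \cite[\S2]{JS}, two composites of associators and braidings with the same source, target and underlying braid are equal.

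For $\mathbf x=(x_1,x_2)$ and $\mathbf y=(y_1,y_2)$, the interchange morphism from $(x_1x_2)(y_1y_2)$ to $(x_1y_1)(x_2y_2)$ is
\begin{multline*}
h(\mathbf x,\mathbf y)=\omega(x_1,x_2,y_1+y_2)-\omega(x_2,y_1,y_2)+c(x_2,y_1)\\
+\omega(y_1,x_2,y_2)-\omega(x_1,y_1,x_2+y_2).
\end{multline*}
We can pass from $((x_1x_2)(y_1y_2))(z_1z_2)$ to $(x_1(y_1z_1))(x_2(y_2z_2))$ by interchanging twice and then reassociating, or by reassociating and then interchanging twice. Both routes have the same braid: $x_2$ passes over $y_1$ and $z_1$, and $y_2$ passes over $z_1$. Therefore
\[
\omega(x_1+x_2,y_1+y_2,z_1+z_2)-\omega(x_1,y_1,z_1)-\omega(x_2,y_2,z_2)=\delta h(\mathbf x,\mathbf y,\mathbf z).
\]
Now put $\mathbf x=(sx,tx)$, $\mathbf y=(sy,ty)$ and $\mathbf z=(sz,tz)$. The left side becomes $((s+t)^k-s^k-t^k)\omega$. Comparing the coefficients of $s^it^{k-i}$, for an $i$ with $0<i<k$ and $\binom ki$ a unit, we obtain $\omega=\delta g$.

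Suppose now that $k$ is a power of $p$. Here we use only \eqref{e:pent}, and we argue by induction on the largest degree $a$ of $x$ in $\omega$. Let $\omega_a\neq0$ be the corresponding component and $b=k-a$. Then $a\geq1$. The terms of degree $a$ in $x$ in \eqref{e:pent} say that $\omega_a(x,y,z)$ is a cocycle of degree $b$ in $y,z$, with parameter $x$.

If $b$ were a power of $p$ or a sum of two such powers, then $b<k$ would force $b\le2k/p$. This would give
\[
a\geq\frac{p-2}{2}\,b>(m-1)b,
\]
and so $\omega_a=0$ by Lemma \ref{l:weight}. Hence Lemma \ref{l:cocycle}(2) applies. It gives $g(x,y)$ of bidegree $(a,b)$ with
\[
\omega_a(x,y,z)=g(x,y)+g(x,z)-g(x,y+z).
\]
The right side is the component of $\delta g$ of degree $a$ in $x$, and $\delta g$ has no component of larger degree in $x$. The polynomial $\omega-\delta g$ again satisfies \eqref{e:pent} and vanishes when one argument is $0$. It has smaller degree in $x$, so we are done by induction.
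\end{proof}

\begin{proof}[Proof of Theorem \ref{t:bch}]
We construct the $H_k$ inductively, so that \eqref{e:axioms} and the identity
\begin{equation}\label{e:action}
e^{x*y}=e^xe^y
\end{equation}
hold in all $m$-Engel algebras of class at most $k$. For class $1$ there is nothing to do. Let $k\geq2$ and suppose that $H_2,\dots,H_{k-1}$ have been found. Choose $H_k$ arbitrarily for the moment, and let $L$ be a free $m$-Engel algebra of class $k$. By induction the defects
\begin{align*}
\omega(x,y,z)&=(x*y)*z-x*(y*z),\\
c(x,y)&=x*y-(e^xy)*x,\\
\epsilon(x,y)w&=e^{x*y}w-e^xe^yw
\end{align*}
are homogeneous of degree $k$. So their values are central, and they depend on the arguments only modulo $[L,L]$. Note that $x*y=x+y$ whenever $[x,y]=0$, and that $(x+u)*y=x*(y+u)=x*y+u$ for central $u$.

We first show that $\epsilon=0$. The operator $e^u$ depends only on $u$ modulo the centre, and $e^u\epsilon(x,y)=\epsilon(x,y)e^u=\epsilon(x,y)$. Expanding $e^{(x*y)*z}=e^{x*(y*z)}$ shows that $\epsilon(x,y)w$ satisfies the cocycle identity in $x,y$, with parameter $w$. Expanding $e^{x*y}=e^{(e^xy)*x}$ and using $e^{e^xy}e^x=e^xe^y$ shows that it is symmetric. Moreover $\epsilon(x,0)=\epsilon(0,y)=\epsilon(sx,tx)=0$. A component of bidegree $(a,b)$ with $b\geq1$ and $a\geq(p-1)b$ vanishes by Lemma \ref{l:weight}, because
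\[
(p-1)b\geq2mb>(m-1)(b+1).
\]
Thus $\epsilon=0$ by Lemma \ref{l:cocycle}(3).

Next we check that $\omega$ and $c$ satisfy \eqref{e:pent}--\eqref{e:hex2}. Write $*$ as juxtaposition and put ${}^xy=e^xy$. Comparing the five bracketings of $xyzw$ gives \eqref{e:pent}. Since $e^x$ is an automorphism of $L$, it preserves $*$. So we have two chains
\begin{gather*}
(xy)z\to x(yz)\to({}^xy\,{}^xz)x\to{}^xy({}^xz\,x),\\
(xy)z\to({}^xy\,x)z\to{}^xy(xz)\to{}^xy({}^xz\,x),
\end{gather*}
in which each step changes the value by one defect. Adding up the defects gives \eqref{e:hex1}. Put $z'={}^yz$ and $z''={}^xz'$. As $\epsilon=0$, we also have $z''={}^{xy}z$. The chains
\begin{gather*}
x(yz)\to(xy)z\to z''(xy)\to(z''x)y,\\
x(yz)\to x(z'y)\to(xz')y\to(z''x)y
\end{gather*}
now give \eqref{e:hex2}.

Adding $g$ to $H_k$ adds $\delta g$ to $\omega$ and $g(x,y)-g(y,x)$ to $c$. It does not change $\epsilon$. By Lemma \ref{l:obstruction} we may therefore choose $H_k$ so that $\omega=0$. Then \eqref{e:hex1} and \eqref{e:hex2} say that $c$ is additive in each variable, so $\delta c=0$. Since $c(x,x)=0$, it is antisymmetric. Replacing $H_k$ by $H_k-c/2$ gives $\omega=c=0$ and completes the induction. Since $*$ is addition on commuting elements, $\Gamma(L)$ is a group with $x^k=kx$.

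Suppose that two series satisfy \eqref{e:axioms}, and let $f$ be the lowest homogeneous component of their difference. Then $f$ is a symmetric cocycle and $f(sx,tx)=0$. So $f=0$ by Lemmas \ref{l:cocycle}(3) and \ref{l:weight}. This proves uniqueness. The same argument works over $\QQ$, where the Baker--Campbell--Hausdorff series satisfies \eqref{e:axioms}.
\end{proof}

By uniqueness, $\Gamma(L)$ does not depend on which admissible value of $m$ is used.

\subsection{Proof of Theorem \ref{t:main}}
We write $(u,v)=uvu^{-1}v^{-1}$ for group commutators. In this subsection all Lie algebras are nilpotent and finitely generated as $\ZZ_p$-modules. If such an algebra $L$ is $m$-Engel and $p>2m$, then $\Gamma(L)=\varprojlim\Gamma(L/p^iL)$ is a pro-$p$ group.

\begin{lemma}\label{l:dictionary}
Let $L$ and $L'$ be $m$-Engel, with $p>2m$.
\begin{enumerate}
\item If $X$ generates $L$, then it generates $\Gamma(L)$ topologically. The lower central series of $L$ and $\Gamma(L)$ coincide. Modulo $\gamma_{i+1}(L)$, a left-normed group commutator of weight $i$ equals the corresponding Lie monomial.
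\item The closed subgroups of $\Gamma(L)$ are the subalgebras, and the closed normal subgroups are the ideals. The continuous homomorphisms $\Gamma(L)\to\Gamma(L')$ are the Lie homomorphisms.
\item Two elements commute in $\Gamma(L)$ if and only if they commute in $L$. If $L$ is finite, then $\nu(\Gamma(L))=\nu(L)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{e:axioms}, conjugation by $u$ is the map $e^u$. Hence $(u,v)=(e^uv)*(-v)$, and this equals $[u,v]$ whenever $[u,v]$ is central. Passing to quotients, we get $(u,v)\equiv[u,v]$ modulo $\gamma_{i+2}(L)$ for $u\in\gamma_i(L)$. This gives the statement on commutators. Also, $*$ and $+$ agree on $\gamma_i(L)/\gamma_{i+1}(L)$. So if $S$ is the closed subgroup generated by $X$, then $\gamma_i(S)$ lies in $\gamma_i(L)$ and maps onto $\gamma_i(L)/\gamma_{i+1}(L)$. By descending induction $\gamma_i(S)=\gamma_i(L)$ for all $i$. This proves (1).

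Subalgebras are clearly closed subgroups. Conversely, (1) shows that a closed subgroup equals the subalgebra it generates. The operators $e^y$ and $\ad y$ are polynomials in each other over $R$, so they have the same invariant submodules. Hence closed normal subgroups are ideals, and conversely. Applying the statement on subgroups to graphs in $L\times L'$ gives the statement on homomorphisms.

Finally, $e^y-1$ is the product of $\ad y$ and a unit that commutes with it. Together with (2), this gives (3).
\end{proof}

The next lemma says that central extensions do not lead out of the image of $\Gamma$.

\begin{lemma}\label{l:central}
Let $L$ be an $m$-Engel $p$-Lie ring and $p>2m+2$. Let $\widetilde G$ be a finite $p$-group with a central subgroup $Z$ such that $\widetilde G/Z\cong\Gamma(L)$. Then $\widetilde G\cong\Gamma(\widetilde L)$ for an $(m+1)$-Engel $p$-Lie ring $\widetilde L$, in which $Z$ is a central ideal with $\widetilde L/Z\cong L$.
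\end{lemma}

\begin{proof}
Suppose that $\widetilde G$ has class $r$ and generators $g_1,\dots,g_d$. Let $F$ be the free pro-$p$ group of class $r$, and $\cF$ the free Lie $\ZZ_p$-algebra of class $r$, both on $x_1,\dots,x_d$. There is a natural surjection of graded Lie algebras
\[
\sigma\colon\cF\to\gr F=\bigoplus_i\gamma_i(F)/\gamma_{i+1}(F).
\]
For a closed subgroup $K$ of $F$, let $\gr K\subseteq\gr F$ be the sum of the images of the subgroups $K\cap\gamma_i(F)$.

Let $\cI$ be a graded ideal of $\cF$ with $(m+1)$-Engel quotient. Let $K(\cI)$ be the kernel of the homomorphism $F\to\Gamma(\cF/\cI)$ given by $x_i\mapsto x_i$. By Lemma \ref{l:dictionary}(1), this homomorphism maps each $\gamma_i(F)$ onto $\gamma_i(\cF/\cI)$, and the induced map on $\gr F$ composed with $\sigma$ is the projection $\cF\to\cF/\cI$. Therefore
\[
\gr K(\cI)=\sigma(\cI).
\]

Let $\cE$ be the ideal of consequences of the $m$-Engel identity. Then $\cE$ and $[\cE,\cF]$ are graded, and $\cF/[\cE,\cF]$ is $(m+1)$-Engel. Put $K=K(\cE)$ and $K_1=K([\cE,\cF])$. The image of $K$ in $\Gamma(\cF/[\cE,\cF])$ is central, so $(K,F)\le K_1$. On the other hand,
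\[
\gr(K,F)\supseteq[\sigma(\cE),\gr F]=\sigma([\cE,\cF])=\gr K_1.
\]
As $F$ is nilpotent, it follows that $K_1=(K,F)$.

Now map $F$ onto $\widetilde G$ by $x_i\mapsto g_i$. The composite $F\to\widetilde G\to\Gamma(L)$ factors through $\Gamma(\cF/\cE)$, because $L$ is $m$-Engel. Thus $K$ maps into $Z$, and $K_1$ maps to $1$. So $\widetilde G$ is a quotient of $\Gamma(\cF/[\cE,\cF])$, and Lemma \ref{l:dictionary} finishes the proof.
\end{proof}

Each central extension may raise the Engel length by one. We now use the bound on $\nu$ to bring it down again. The computation is in the spirit of Higgins \cite{Hig}.

\begin{lemma}\label{l:descent}
Let $p>8n$ and let $L$ be a $p$-Lie ring with $\nu(L)\le n$. If $L/Z(L)$ is $(4n-1)$-Engel, then so is $L$.
\end{lemma}

\begin{proof}
Let $y\in L$ and $D=\ad y$. Then $D^{4n-1}L$ is central and $D^{4n}=0$. Fix $u,v\in L$ and put
\[
b_i=[D^iu,D^{6n-2-i}v]\qquad(0\le i\le6n-2).
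\]
For $0\le i\le2n-2$, the Leibniz rule gives
\[
0=D^{4n}[D^iu,D^{2n-2-i}v]=\sum_{j=0}^{4n}\binom{4n}{j}b_{i+j}.
\]
Hence $(-1)^ib_i$ is a polynomial in $i$ of degree less than $4n$, with coefficients in $L$. It vanishes for $0\le i\le2n-1$ and for $4n-1\le i\le6n-2$, since one entry of the bracket is then central. These are $4n$ integers that are distinct modulo $p$. So all the $b_i$ are zero.

In particular $b_{3n-1}=0$, which means that $A=D^{3n-1}L$ is an abelian subring. It is invariant under $D$, so $D^nA=0$. Thus $D^{4n-1}=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Put $m=4n-1$, so that $p>2m+2$. The invariant $\nu$ does not increase on passing to quotients. By Lemma \ref{l:descent} and induction on the order, every $p$-Lie ring $L$ with $\nu(L)\le n$ is $m$-Engel. So $\Gamma(L)$ is defined. By Lemma \ref{l:dictionary}, $\nu(\Gamma(L))\le n$, the functor $\Gamma$ is fully faithful, and subgroups and normal subgroups are as stated.

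Let $G\neq1$ be a finite $p$-group with $\nu(G)\le n$. By induction on the order, $G/Z(G)\cong\Gamma(L)$ for an $m$-Engel $p$-Lie ring $L$. Lemma \ref{l:central} gives $G\cong\Gamma(\widetilde L)$, and $\nu(\widetilde L)=\nu(G)\le n$ by Lemma \ref{l:dictionary}(3).
\end{proof}

\begin{example}
The following variant of Kuz'min's construction \cite{Kuz} gives explicit groups to which Theorem \ref{t:main} applies and Lazard's theorem does not. Let $2\le n<p$, and let $C$ be the quotient of $\FF_p[t_1,\dots,t_n]$ by the symmetric polynomials without constant term. This ring is non-zero in degree $\binom n2$, and it is generated by the elements $\tau_i=t_i-t_{i+1}$. Let $J$ be the associative $\FF_p$-algebra generated by the matrices
\[
X=\diag(t_1,\dots,t_n),\qquad Y=\sum_{i<n}E_{i,i+1},\qquad Z=E_{12}
\]
over $C$. Each element of $J$ is triangular, with diagonal $f(t_1),\dots,f(t_n)$ for some $f$ with $f(0)=0$. So its $n$-th power is zero by the Cayley--Hamilton theorem. Hence the Lie algebra $L$ generated by $X,Y,Z$ is $(2n-1)$-Engel. On the other hand,
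\[
[(\ad X)^{a_1}Z,(\ad X)^{a_2}Y,\dots,(\ad X)^{a_{n-1}}Y]=\tau_1^{a_1}\cdots\tau_{n-1}^{a_{n-1}}E_{1n},
\]
so $L$ has class at least $\binom n2+n-1$. With $n=\lfloor p/16\rfloor$ we obtain three-generator groups with $8\nu<p$ whose class grows quadratically with $p$.
\end{example}

\subsection{The fake degree conjecture}
Once the group law is available, the first part of Corollary \ref{c:orbit} follows by the usual argument of the orbit method (compare \cite{Kaz,BS}). We give it in full, since the standard references assume class less than $p$.

\begin{proof}[Proof of Corollary \ref{c:orbit}]
(1) Let $\lambda\in\Hom(L,\mathbb C^*)$ have orbit $\Omega$. Write $\perp$ for orthogonality with respect to the alternating pairing $\lambda([u,v])$. Since $(e^x-1)L=[x,L]$, the stabilizer of $\lambda$ in $G$ is $L^\perp$.

We claim that $L$ has a subring $B$ with $B^\perp=B$. If $L^\perp=L$, take $B=L$. Otherwise choose an ideal $I$ that is minimal among those not contained in $L^\perp$. It contains an ideal of $L$ of index $p$, which lies in $L^\perp$. So $I\subseteq I^\perp$, and $I^\perp$ is a proper subring by the Jacobi identity. By induction $I^\perp$ has a subring $B$ with $B^\perp\cap I^\perp=B$. Then $I\subseteq B$, so $B^\perp\subseteq I^\perp$. This proves the claim.

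We have $|L:B|=|B:L^\perp|=|\Omega|^{1/2}$. Since $x*y-x-y\in[B,B]$ for $x,y\in B$, the restriction $\lambda|_B$ is a linear character of $\Gamma(B)$. Let $T$ be the set of all $\mu\in\Hom(L,\mathbb C^*)$ that agree with $\lambda$ on $B$. The $\Gamma(B)$-orbit of $\lambda$ lies in $T$ and has $|B:L^\perp|=|T|$ elements. Thus $T\subseteq\Omega$. The extension of $\lambda|_B$ by zero is $|T|^{-1}\sum_{\mu\in T}\mu$, and so the character induced from $\lambda|_B$ is
\[
|L:B|\,|\Omega|^{-1}\sum_{\mu\in\Omega}\mu=|\Omega|^{-1/2}\sum_{\mu\in\Omega}\mu.
\]
These characters are orthonormal, and the squares of their degrees add up to $|G|$. Hence they are all the irreducible characters.

(2) We work in the variety of associative $R$-algebras satisfying $x^n=0$. Its members are $(2n-1)$-Engel as Lie algebras, and $p>2(2n-1)$. The map $E(x)=\sum_{i<n}x^i/i!$ is a bijection $J\to1+J$, and $E(x)yE(x)^{-1}=e^xy$. So the law $x\circ y=E^{-1}(E(x)E(y))$ satisfies \eqref{e:axioms}. It also satisfies $sx\circ tx=(s+t)x$.

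The lowest homogeneous component $f$ of $x\circ y-x*y$ is therefore a symmetric cocycle with $f(sx,tx)=0$. A word of bidegree $(a,b)$ with $b\geq1$ and $a\geq(p-1)b$ has $a>(n-1)(b+1)$, so it contains $x^n$. By Lemma \ref{l:cocycle}(3), the two laws agree. Thus $E$ is an isomorphism $\Gamma(J)\to1+J$ compatible with the actions on $J$. A non-trivial additive character of the field identifies $J^*$ with $\Hom(J,\mathbb C^*)$, and (1) applies.
\end{proof}

\subsection{Proof of Theorem \ref{t:schur}}
If $L=\cF/\mathcal R$ with $\cF$ a free Lie ring, then
\[
\M(L)=(\mathcal R\cap[\cF,\cF])/[\mathcal R,\cF],
\]
and $\B_0(L)$ is the quotient of $\M(L)$ by the classes of the brackets $[u,v]$ that lie in $\mathcal R$. A \emph{stem extension} is a central extension whose kernel lies in the derived subgroup or subring. We use the following standard facts, which hold for finite groups and for finite Lie rings (see \cite{EHZ,Mor12,APN}). The kernel of a stem extension is a quotient of the Schur multiplier. There is a stem extension whose kernel is the whole multiplier, called a \emph{cover}. The Bogomolov multiplier is the kernel of a cover modulo the commutators that it contains.

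\begin{proof}[Proof of Theorem \ref{t:schur}]
(1) A stem extension of $L$ is an $(m+1)$-Engel $p$-Lie ring, so $\Gamma$ takes it to a stem extension of $G$ with the same kernel. By Lemma \ref{l:central}, every stem extension of $G$ arises in this way. Comparing orders, we see that a cover of $G$ has the form $\Gamma(\widetilde L)$ for a cover $\widetilde L$ of $L$. If $Z$ is its kernel, then $\M(G)\cong Z\cong\M(L)$.

For $u,v\in\widetilde L$, Lemma \ref{l:dictionary}(3) shows that $(u,v)\in Z$ if and only if $[u,v]\in Z$. In that case the two elements are equal. Hence $\B_0(G)\cong\B_0(L)$. Finally, put $q=\exp G$. Then $qL=0$, so $q\widetilde L\subseteq Z$ and $q[\widetilde L,\widetilde L]=[q\widetilde L,\widetilde L]=0$. Therefore $qZ=0$.

(2) We first show that a finite $p$-group $P$ with $p>8\nu_0(P)+8$ is regular. Let $x,y\in P$ and put $H=\langle x,y\rangle/(\langle x,y\rangle')^p$. If $g\in H$ normalizes an abelian section $A$ of $H$, then $(g-1)A$ is elementary abelian, because it is generated by images of elements of $H'$. So $\nu(H)\le\nu_0(P)+1$. By Theorem \ref{t:main}, $H=\Gamma(L)$ for some $L$, and $p[L,L]=0$. Thus in $H$ we have
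\[
(xy)^p=p(x*y)=px+py=x^py^p.
\]
This proves that $P$ is regular.

Now let $\widetilde G$ be a cover of $G$, with kernel $Z$. Suppose that $y$ normalizes an elementary abelian section $U/W$ of $\widetilde G$. Then $(y-1)^{\nu_0(G)}$ kills $UZ/WZ$, so it maps $U/W$ into the image of $U\cap Z$. Hence $\nu_0(\widetilde G)\le\nu_0(G)+1$, and both $\widetilde G$ and $G$ are regular.

Let $q=\exp G$. In a regular $p$-group, $(x^q,y)=1$ implies $(x,y)^q=1$, and the elements of order dividing $q$ form a subgroup (\cite[III.10.5 and III.10.6]{Hup}). All $q$-th powers in $\widetilde G$ are central, so $\widetilde G'$ has exponent dividing $q$. Since $\M(G)\cong Z\le\widetilde G'$, the theorem follows.
\end{proof}

\end{document}
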